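\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\CC}{\mathbf C}
\newcommand{\HH}{\mathbf H}
\newcommand{\bF}{\breve F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cM}{\mathcal M}
\newcommand{\wh}{\widehat}
\newcommand{\ol}{\overline}
\newcommand{\ur}{\mathrm{ur}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Spec}{Spec}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\title{Stable packets of wild supercuspidal representations}
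\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a simply connected semisimple group over a $p$-adic field, with $p$ arbitrary. We consider the supercuspidal representations containing a rational form of a multiplicative local system with bounded intertwining. These include the epipelagic representations and their analogues in every depth. We prove that the span of their characters is preserved by stable averaging and by every endoscopic projector, and that their sum weighted by formal degrees is stable on the elliptic set. In particular, an $L$-packet cannot leave the stable orbit of a stable functional, however wild the representation is.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper asks which supercuspidal representations of a $p$-adic group can share an $L$-packet. We treat a class that contains the epipelagic representations of Reeder and Yu \cite{RY14}, with no condition on the residue characteristic or on the depth.

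No local Langlands correspondence is known in this generality, so the term ``$L$-packet'' needs an explanation. Let $P_1$ be the operator that averages a class function on the elliptic regular elements over each stable conjugacy class. We call a finite set of supercuspidal representations a \emph{union of $L$-packets} if $P_1$ preserves the span of their characters.

This has its usual meaning whenever the correspondence and its endoscopic character identities are known, for instance for $\mathrm{Sp}_{2n}$ \cite{Art13}. Indeed, $P_1\Theta_\pi$ is then a non-zero multiple of the stable character of the packet of $\pi$, in which every member of the packet occurs.

\subsection{Tame packets and unipotent packets}

Reeder and Yu build their representations from a functional $\lambda$ on a Moy--Prasad quotient that is stable in the sense of invariant theory. Their construction works for every $p$. In the tame case Kaletha \cite{Kal15} arranged these representations into packets. Feng, Ronchetti and Tsai \cite{FRT} computed his packets for certain families on ramified unitary groups. One of their findings is that the functionals occurring in a packet are conjugate over the algebraic closure of the residue field. Tam \cite{Tam26} has since described epipelagic packets of classical groups.

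For general groups, the stability of explicit packets has been proved for tame representations and large $p$, by means of character formulas \cite{DR09,Kal15,FKS23}. Fu \cite{Fu25} and Kazhdan--Varshavsky \cite{KV25} proved, for all $p$, stability and an endoscopic decomposition for the Fargues--Scholze packet of an elliptic parameter. Their results do not say which explicit representations belong to such a packet. The work of Cotner and Feng \cite{CF26} on that question concerns Yu's tame representations.

There is a second notion of packet, for connected unipotent groups over finite fields: the $\mathbb L$-packets of Boyarchenko and Drinfeld. These are described by geometric conjugacy classes of multiplicative local systems on subgroups. In \cite[Remark 2.8]{Boy10}, Boyarchenko records an analogy due to Bezrukavnikov, according to which $\mathbb L$-packets resemble certain unions of Langlands' $L$-packets.

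\subsection{Outline of results}

We turn this analogy into a theorem. Roughly, it says that \emph{the supercuspidal representations whose inducing data are conjugate over the maximal unramified extension form a union of $L$-packets}, provided that the data still have bounded intertwining over that extension. The phenomenon found in \cite{FRT} therefore persists for all tamely ramified simply connected groups, in all depths and for all $p$. This includes depths whose denominator is divisible by $p$, which Yu's construction never produces.

We compute neither characters nor parameters. Instead we compress $P_1$ to the span of the given characters, do the same over every unramified extension, and compare two integrality properties of the resulting matrices. Their entries have bounded denominators, by a theorem of Hansen, Kaletha and Weinstein \cite{HKW22}. The traces of their powers are, up to a small error, sums of powers of Frobenius eigenvalues with integer multiplicities. We show that the two properties together force the matrices to be projectors.

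The idea of applying \cite{HKW22} to stability comes from \cite{Fu25,KV25}. The idea of reading endoscopy from the action of a centralizer on the cohomology of an affine Springer fiber comes from \cite{GKM04,BV21}. Definition \ref{def:pair} is modeled on the admissible pairs of \cite{Boy10}.

\begin{remark}
Our sets usually contain several $L$-packets, and we do not separate them in general. For epipelagic representations, Theorem \ref{thm:epi} reduces this to deciding which members of an explicit finite basis are stable. We also do not identify the transfers to endoscopic groups. Finally, Definition \ref{def:pair} forces the inducing data to remain supercuspidal over all unramified extensions, so it excludes the data attached to unramified tori.
\end{remark}

\subsection{Precise statement of results}

Let $F/\Q_p$ be a finite extension with residue field $k$. Let $\bF$ be the completion of its maximal unramified extension, with Frobenius $\sigma$. Let $G$ be a simply connected semisimple group over $F$. We regard $G(\bF)$ as the group of $\ol k$-points of the Witt vector loop group.

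\subsubsection{Cuspidal pairs}
Let $U\subset G(\bF)$ be a $\sigma$-stable, bounded, open, connected pro-unipotent subgroup. Let $\cL$ be a multiplicative local system, defined over $k$, on a finite-dimensional quotient of $U$. Let $N\subset G(\bF)$ be the stabilizer of $(U,\cL)$ under conjugation.

\begin{defn}\label{def:pair}
The pair $(U,\cL)$ is \emph{cuspidal} if $N$ is bounded and, for every $g\in G(\bF)\smallsetminus N$, the restrictions of $\cL$ and ${}^g\cL$ to $(U\cap{}^gU)^0$ are not isomorphic.
\end{defn}

If the coset $gN$ is fixed by $\sigma$, we call ${}^g(U,\cL)$ a \emph{rational form} of the pair. Its trace of Frobenius is a character $\chi_g$ of ${}^gU\cap G(F)$. Let $\Sigma(U,\cL)$ be the set of irreducible smooth representations of $G(F)$ that contain some $\chi_g$. Write $\Theta_\pi$ for the character of $\pi$ and $d(\pi)$ for its formal degree. The endoscopic projectors $P_s$, one of which is $P_1$, are recalled in \S\ref{sec:proj}.

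\begin{thm}\label{thm:main}
Let $(U,\cL)$ be a cuspidal pair. Then $\Sigma=\Sigma(U,\cL)$ is a finite set of supercuspidal representations with the following properties.
\begin{enumerate}
\item Every $P_s$ preserves the span of $\{\Theta_\pi:\pi\in\Sigma\}$. In particular, $\Sigma$ is a union of $L$-packets.
\item The sum $\sum_{\pi\in\Sigma}d(\pi)\Theta_\pi$ is constant on elliptic regular stable classes. If $G$ is quasi-split, it is a stable distribution.
\end{enumerate}
\end{thm}

\subsubsection{Stable functionals}
Suppose that $G$ splits over a tame extension. Let $x$ be a point of the building of $G(F)$, let $r>0$, and let $G_{x,r}\subset G(\bF)$ be the Moy--Prasad subgroup. The reductive group $\mathsf G=G_{x,0}/G_{x,0+}$ acts on $\mathsf V=G_{x,r}/G_{x,r+}$. Let $\lambda\in\mathsf V^*(k)$ be \emph{stable}: its orbit is closed and its stabilizer $A\subset\mathsf G(\ol k)$ is finite. A fixed non-trivial character of $k$ turns $\lambda$ into a character $\chi_\lambda$ of $G_{x,r}\cap G(F)$.

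\begin{cor}\label{cor:stable}
Let $\Sigma(\lambda)$ be the set of irreducible representations containing $\chi_{\lambda'}$ for some $\lambda'\in\mathsf V^*(k)\cap\mathsf G(\ol k)\lambda$. The conclusions of Theorem \ref{thm:main} hold for $\Sigma(\lambda)$.
\end{cor}

In higher depth the theorem gives much finer sets.

\begin{cor}\label{cor:BD}
Suppose $A=1$, and put $H=G_{x,0+}/G_{x,r+}$. Let $\mathcal P$ be an $\mathbb L$-packet of $H(k)$ with a member on which $\mathsf V(k)$ acts by $\chi_\lambda$. Then the representations $\pi_\rho=\ind_{G_{x,0+}\cap G(F)}^{G(F)}\rho$, for $\rho\in\mathcal P$, form a union of $L$-packets. The sum $\sum_{\rho\in\mathcal P}\dim(\rho)\Theta_{\pi_\rho}$ is stable in the sense of Theorem \ref{thm:main}(2).
\end{cor}

For example, $A=1$ when $G$ is split of type $G_2$, $F_4$ or $E_8$, the point $x$ is the barycenter of an alcove, and $r\in\frac1h+\Z$ for the Coxeter number $h$. The primes $2$, $3$ and $5$ are allowed.

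\subsubsection{Epipelagic representations}
Now suppose $G_{x,r}=G_{x,0+}$, and let $N$ be the preimage of $A$ in $G_{x,0}$. Assume that $\lambda$ extends to a $k$-homomorphism $N\to\mathbf G_a$, and fix an extension. One exists if $p\nmid|A|$, and for all $p$ if $G$ is split (see \S\ref{ssec:epi}). Then $\Sigma(\lambda)$ consists of representations $\pi(\xi,\psi)$, where $\xi$ runs over the $\sigma$-conjugacy classes in $A$ and $\psi$ over the irreducible characters of $Z_A(\xi\sigma)$.

Let $\cM$ be a $\sigma$-stable irreducible conjugation-equivariant vector bundle on the finite set $A$. Extend the equivariance to $A\rtimes\langle\sigma\rangle$, with $\sigma$ acting with finite order. Define the \emph{almost character}
\[
R_\cM=\sum_{\xi,\psi}c_{\xi,\psi}\,\Theta_{\pi(\xi,\psi)},\qquad
c_{\xi,\psi}=\frac1{|Z_A(\xi\sigma)|}\sum_{a\in Z_A(\xi\sigma)}\tr(\xi\sigma\mid\cM_a)\,\ol{\psi(a)}.
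\]

\begin{thm}\label{thm:epi}
The $R_\cM$ form an orthonormal basis of the span of the characters of $\Sigma(\lambda)$, and each lies in the image of a single $P_s$. In particular, the combinations fixed by $P_1$ are spanned by a subset of the $R_\cM$.
\end{thm}

\section{Notation}

\begin{itemize}
\item Let $q=|k|$, let $\varpi$ be a uniformizer of $F$, and normalize the valuation by $v(\varpi)=1$. We write $F_n\subset F^{\ur}$ for the unramified extension of degree $n$, $k_n$ for its residue field and $\Gamma_n$ for its absolute Galois group. The inertia group is $I$.

\item We fix $\ell\ne p$ and an isomorphism $\ol\Q_\ell\cong\CC$. Varieties over $k$ are taken up to perfection. Traces on graded spaces are alternating.

\item A \emph{Lefschetz sequence} is a finite sum $n\mapsto\sum m_\alpha\alpha^n$ with $\alpha\in\CC^\times$ and $m_\alpha\in\Z$. A family of functions $f_n\colon Y(k_n)\to\CC$ on a $k$-variety $Y$ is \emph{geometric} if it is the trace of Frobenius on a $\Z$-linear combination of constructible Weil sheaves. Geometric functions are closed under products, pullback, summation along fibers and multiplication by $q^{\pm n}$. On a point they are Lefschetz sequences.

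\item Since $G$ is simply connected, the stabilizer $K\subset G(\bF)$ of a point of the building is a parahoric subgroup. We write $\mathfrak k$ for its Lie lattice, $K(m)$ for its congruence subgroups, and $K_m=K/K(m)$, a connected algebraic group. We always take $m$ large, so that $K(m)=\exp(\varpi^m\mathfrak k)$. The quotient $G(\bF)/K$ is an increasing union of projective varieties \cite{Zhu17,BS17}. If $K$ is $\sigma$-stable we put $K[n]=K\cap G(F_n)$.

\item For $\gamma\in G$, let $D(\gamma)$ be the Weyl discriminant and put $\delta(\gamma)=v(D(\gamma))$. ``Regular'' means regular semisimple, and elliptic elements are assumed regular. The centralizer $T$ of a regular element is a torus.
\end{itemize}

\section{Representations attached to cuspidal pairs}\label{sec:reps}

Fix a cuspidal pair $(U,\cL)$. Since $N$ is bounded and $\sigma$-stable, it lies in the stabilizer $K$ of a point $x$ of the building of $G(F)$. Choose $m$ such that $K(m)\subset U$ and $\cL$ lives on $U_m=U/K(m)$. The pair is also cuspidal over each $F_n$. Let $\Sigma_n$ be the resulting set of representations of $G(F_n)$. By Lang's theorem for $K$, every rational form over $F_n$ is $G(F_n)$-conjugate to one with $g\in K$.

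\subsection{The idempotent}
Extend each $\chi_g$ by zero, and define a function on $K_m(k_n)$ by
\[
\epsilon_n=|U_m(k_n)|^{-1}\sum_{gN\in(K/N)(k_n)}\chi_g .
\]
Let $\cT_n$ be the set of irreducible representations of $K_m(k_n)$ containing one of these $\chi_g$.

\begin{lemma}\label{lem:idem}
The function $\epsilon_n$ is the central idempotent $|K_m(k_n)|^{-1}\sum_{\tau\in\cT_n}\dim(\tau)\tr\tau$. The map $\tau\mapsto\pi_\tau=\ind_{K[n]}^{G(F_n)}\tau$ is a bijection $\cT_n\to\Sigma_n$, and each $\pi_\tau$ is supercuspidal.
\end{lemma}

\begin{proof}
A multiplicative local system on a connected group over $k_n$ is determined by its trace function \cite[Remark 2.10]{Boy10}. So if $gN\ne g'N$ are $\sigma^n$-fixed cosets in $G(\bF)/N$, then $\chi_g$ and $\chi_{g'}$ differ on their common domain. Hence $\epsilon_n$ is a sum of orthogonal idempotents permuted by $K_m(k_n)$. This proves the first claim.

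For the same reason, $y\in G(F_n)$ intertwines $\chi_g$ with $\chi_{g'}$ only if $ygN=g'N$. Let $\rho$ be an irreducible representation of ${}^gN\cap G(F_n)$ lying above $\chi_g$, with $g\in K$. By the usual intertwining criterion, $\rho$ induces an irreducible supercuspidal representation of $G(F_n)$. Two such $\rho$ induce the same representation only if they are conjugate under $K[n]$. By Frobenius reciprocity, every member of $\cT_n$ and of $\Sigma_n$ is induced from some $\rho$.
\end{proof}

\subsection{The sheaf}
Multiplicative local systems on a connected unipotent group have no non-trivial automorphisms and are parametrized by a perfect scheme \cite[Appendix A]{Boy10}. Therefore $N_m=N/K(m)$ is closed in $K_m$, and $\cL$ is canonically $N_m$-equivariant. So $\cL$ defines a local system on $K_m\times^{N_m}U_m$. Let $\cE$ be its direct image with compact supports under $(g,u)\mapsto gug^{-1}\in K_m$, Tate twisted so that its trace function is $\epsilon_n$.

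\begin{lemma}\label{lem:cusp}
Let $R$ be the unipotent radical of a proper parabolic subgroup of $G$ over $F^{\ur}$. Let $J$ be the image of $R(\bF)\cap K$ in $K_m$. Then $H_c^*(hJ,\cE)=0$ for all $h\in K_m(\ol k)$.
\end{lemma}

\begin{proof}
The fiber of the preimage of $hJ$ over a point $gN\in K/N$ is empty or is a coset of $J_g=J\cap{}^gU_m$. A non-trivial multiplicative local system on a connected group has no compactly supported cohomology. So it suffices to show that ${}^g\cL$ is non-trivial on $J_g^0$.

Suppose it is trivial. Then $\chi_g$ is trivial on $J_g^0(k_n)$ whenever everything is defined over $k_n$. Replacing $n$ by $ni$ raises the value of $\chi_g$ at a given point to the $i$th power. Hence $\chi_g$ is trivial on all of $J_g(k_n)$ for sufficiently divisible $n$, and its integral over $R(F_n)$ is non-zero. This is impossible, since by Lemma \ref{lem:idem} the function $\chi_g$ is a sum of supercuspidal matrix coefficients.
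\end{proof}

\subsection{Stable functionals}
We now deduce the two corollaries from Theorem \ref{thm:main}.

\begin{proof}[Proof of Corollary \ref{cor:stable}]
Let $U=G_{x,r}$, and let $\cL_\lambda$ be the pullback of the Artin--Schreier sheaf by $\lambda$. We check that this pair is cuspidal, following the argument of \cite[\S2]{RY14}.

Suppose $gx\ne x$, and choose an apartment over $\bF$ containing both points. Let $\mathsf V^+\subset\mathsf V$ be the sum of the weight spaces whose weights are positive on $gx-x$. It is the image of a connected subgroup of $G_{x,r}\cap G_{gx,r+}$, generated by affine root groups. By the Hilbert--Mumford criterion, $\lambda$ is non-zero on $\mathsf V^+$. So $\cL_\lambda$ is non-trivial on this subgroup, whereas ${}^g\cL_\lambda$ is trivial on it.

If $gx=x$, then $g$ normalizes $U$ and ${}^g\cL_\lambda=\cL_{g\lambda}$. Thus the pair is cuspidal, and $N$ is the preimage of $A$ in $G_{x,0}$. Taking $K=G_{x,0}$ shows that $\Sigma(U,\cL_\lambda)=\Sigma(\lambda)$.
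\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:BD}]
By \cite[Theorem 2.14]{Boy10}, $\mathcal P$ consists of the irreducible representations containing a rational form of an \emph{admissible pair} $(U',\cL')$ for $H$. Let $N'$ be its stabilizer in $H$. Admissibility means three things: $N'^0/U'$ is commutative; the commutator pairing that $\cL'$ defines on it has finite kernel; and the non-isomorphism condition of Definition \ref{def:pair} holds for $g\in H\smallsetminus N'$.

Since $\mathsf V$ is connected and central in $H$, the second condition gives $\mathsf V\subset U'$. Comparing trace functions gives $\cL'|_{\mathsf V}\cong\cL_\lambda$. Inflate $(U',\cL')$ to $G_{x,0+}$. The condition of Definition \ref{def:pair} holds for $g\in G_{x,0+}$ by admissibility. It holds for all other $g$ by the preceding proof, since $A=1$. So the inflated pair is cuspidal. By Lang's theorem for $G_{x,0+}$, its set $\Sigma$ is $\{\pi_\rho:\rho\in\mathcal P\}$. The $\pi_\rho$ are irreducible and distinct, as in Lemma \ref{lem:idem}, and $d(\pi_\rho)$ is proportional to $\dim\rho$.
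\end{proof}

\section{Endoscopic projectors}\label{sec:proj}

\subsection{The elliptic inner product}
Let $\mathcal H_n$ be the $L^2$-space of elliptic conjugacy classes in $G(F_n)$. The measure $\mu$ is given locally on an elliptic torus by $|D(t)|\,dt$, where $dt$ is the Haar probability measure.

Write $\Theta_\tau$ for the character of $\pi_\tau$, and extend $\tr\tau$ by zero to $G(F_n)$. This function is a sum of supercuspidal matrix coefficients. By \cite{HC70}, its regular non-elliptic orbital integrals vanish, and for elliptic $\gamma$ we have
\begin{equation}\label{eq:frob}
\Theta_\tau(\gamma)=\sum_{g\in G(F_n)/K[n]}\tr\tau(g^{-1}\gamma g).
\end{equation}
For any locally integrable class function $\Phi$, Weyl's integration formula therefore gives
\begin{equation}\label{eq:weyl}
\frac1{\operatorname{vol}K[n]}\int_{K[n]}\Phi\cdot\ol{\tr\tau}=\langle\Phi,\Theta_\tau\rangle_{\mathcal H_n}.
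\end{equation}
In particular the $\Theta_\tau$ are orthonormal, and their inner products with virtual characters are integers. Let $E_n$ be the orthogonal projector onto their span.

\subsection{Definition of the projectors}
Let $\gamma\in G(F_n)$ be regular with centralizer $T$. By Kottwitz \cite{Kot85}, the group $B(T)=T(\bF)/(\sigma^n-1)T(\bF)$ is isomorphic to $X_*(T)_{\Gamma_n}$. Its character group is thus $\wh T^{\Gamma_n}$, which embeds in $\wh G$ canonically up to conjugacy.

Suppose $\gamma$ is elliptic. Then $B(T)$ is finite. As $G$ is simply connected, $B(T)$ indexes the conjugacy classes in the stable class of $\gamma$: to $t$ corresponds $\gamma_t=g\gamma g^{-1}$, where $g\in G(\bF)$ and $g^{-1}\sigma^n(g)=t$. For an orbit $s$ of $\wh G\rtimes\Gamma_1$ on the semisimple elements of $\wh G$, put
\[
(P_s\Phi)(\gamma)=\sum_{\kappa\in\wh T^{\Gamma_n}\cap s}\ \frac1{|B(T)|}\sum_{t\in B(T)}\kappa(t)^{-1}\Phi(\gamma_t).
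\]
The $P_s$ are mutually orthogonal self-adjoint projectors on $\mathcal H_n$ with sum $1$. They commute with multiplication by functions of $\delta$.

Let $e$ be the order of the automorphism group of the root datum of $G$. It kills $B(T)$. So only the finite set $\mathcal S$ of orbits with $s^e=1$ matters, for every $n$.

\subsection{Bounded denominators}
For a representation $V$ of $\wh G$, with weight spaces $V_\nu$, define
\[
(\mathbb T_V\Phi)(\gamma)=\sum_{\nu\in X_*(T)}\dim(V_\nu)\,\Phi(\gamma_\nu).
\]
We use the following result, which does not assume the local Langlands correspondence.

\begin{thm}[{\cite[Definition 3.2.7 and Theorem 6.5.2]{HKW22}}]\label{thm:HKW}
If $\pi$ is a smooth representation of $G(F_n)$ of finite length, then $\mathbb T_V\Theta_\pi$ is the restriction to the elliptic set of a $\Z$-linear combination of irreducible characters.
\end{thm}

This is the case $b=1$ of their theorem. The virtual representation is cut out from the cohomology of a space of local shtukas, and it has finite length by \cite[Corollary I.7.3]{FS}.

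Let $Q_s(n)$ be the matrix of $E_nP_sE_n$ in the basis $\{\Theta_\tau\}$, and let $\zeta$ be a primitive $e$th root of unity.

\begin{cor}\label{cor:denom}
There is an integer $M\ge1$, independent of $n$, such that $MQ_s(n)$ has entries in $\Z[\zeta]$ for all $s\in\mathcal S$. The automorphism $\zeta\mapsto\zeta^a$ carries $Q_s(n)$ to $Q_{s^a}(n)$.
\end{cor}

\begin{proof}
The operator $\mathbb T_V$ multiplies the Fourier component indexed by $\kappa$ by $\tr(\kappa\mid V)$. The elements with $\kappa^e=1$ form finitely many conjugacy classes in $\wh G$. On these classes the characters of $\wh G$ take values in $\Z[\zeta]$ and span all functions. So the indicator function of $s$ is a finite sum $\sum_Vc_V\tr(\,\cdot\mid V)$ with $c_V\in\Q(\zeta)$, and $P_s=\sum_Vc_V\mathbb T_V$ for all $n$. Applying $\zeta\mapsto\zeta^a$ to the $c_V$ gives the indicator function of $s^a$. Finally, $\langle\mathbb T_V\Theta_\tau,\Theta_{\tau'}\rangle\in\Z$ by Theorem \ref{thm:HKW}.
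\end{proof}

\section{Stability of the packets}

\subsection{Overview}
We must show that $Q_s(1)$ is a projector. Let $1_{\le d}$ be the indicator function of $\{\delta\le d\}$, and let $Q_{s,d}(n)$ be the matrix of $E_nP_s1_{\le d}E_n$. Put
\[
u_n=q^{-n\dim K_m}|K_m(k_n)|.
\]
This is a Lefschetz sequence tending to $1$. In \S\S\ref{ssec:fibers}--\ref{ssec:families} we show that $u_n^j\tr Q_{s,d}(n)^j$ is a Lefschetz sequence. The appendix shows that the truncation is harmless as $n\to\infty$. In \S\ref{ssec:assembly} we conclude, first for large $n$ and then for $n=1$.

\subsection{The cohomology of affine Springer fibers}\label{ssec:fibers}
Let $X=G(\bF)/K(m)$, a $K_m$-torsor over $G(\bF)/K$. For a bounded regular element $\gamma\in G(F^{\ur})$ with centralizer $T$, put
\[
X_\gamma=\{gK(m):g^{-1}\gamma g\in K\}.
\]
It maps to $K_m$ by $g\mapsto g^{-1}\gamma g$. For $y\in K_m(\ol k)$, let $\cE_y$ be the pullback of $\cE$ by $g\mapsto y^{-1}g^{-1}\gamma g$. For a subvariety $B\subset G(\bF)/K$, let $X(B)$ and $X_\gamma(B)$ be the parts lying over $B$. Define
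\[
\HH(\gamma,y)=\varprojlim_BH_c^*(X_\gamma(B),\cE_y),
\]
where $B$ runs over the closed subvarieties.

In the next two statements, $K'$ is the stabilizer of any point $x'$ of the building of $G(\bF)$. The element $\gamma$ ranges over the elements of $K'\cap G(F^{\ur})$ with $\delta(\gamma)\le d$.

\begin{lemma}\label{lem:const}
For all large $m'$, uniformly in $\gamma$, every $\gamma'\in\gamma K'(m')$ can be written as $a\gamma ta^{-1}$ with $a\in K'$ and $t\in T(\bF)$, in such a way that:
\begin{enumerate}
\item $\gamma t$ is regular, and $X_{\gamma t}=X_\gamma$ with the same map to $K_m$;
\item $\gamma'\mapsto a$ is a morphism;
\item $a$ and $t$ are defined over $F_n$ if $K'$, $\gamma$ and $\gamma'$ are.
\end{enumerate}
\end{lemma}

\begin{proof}
The characteristic polynomial of $\Ad\gamma^{-1}-1$ on $\mathfrak g/\mathfrak t$ is integral, and its constant term has valuation at most $d$. So each $Z\in\varpi^j\mathfrak k'$ can be written as
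\[
Z=Z_1+(\Ad\gamma^{-1}-1)Z_2,\qquad Z_1\in\mathfrak t\cap\varpi^{j-d}\mathfrak k',\quad Z_2\in\varpi^{j-d}\mathfrak k',
\]
with $Z_1,Z_2$ linear in $Z$. Suppose that $m'-2d$ is large, that $j\ge m'$, and that $t\in T\cap K'(m'-d)$. Then
\[
\gamma t\exp(Z)\equiv\exp(Z_2)\,\gamma t\exp(Z_1)\exp(-Z_2)\pmod{K'(j+1)}.
\]
Successive approximation now produces $a$ and $t\in T\cap K'(m'-d)$ satisfying (2) and (3). Moreover $\delta(\gamma t)=\delta(\gamma')=\delta(\gamma)$.

By Lemma \ref{lem:fixed}(1), both $X_\gamma$ and $X_{\gamma t}$ lie over $T(\bF)\Omega$, where $\Omega\subset G(\bF)/K$ is a bounded set depending only on $K'$ and $d$. Take $m'$ so large that $K'(m'-d)\subset gK(m)g^{-1}$ for all $gK\in\Omega$. Since $t$ commutes with $T(\bF)$, we get $g^{-1}tg\in K(m)$ for all $gK\in T(\bF)\Omega$. This proves (1).
\end{proof}

The next result is a sheaf-theoretic form of Harish-Chandra's vanishing lemma for cusp forms \cite{HC70}.

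\begin{prop}\label{prop:finite}
For all sufficiently large $K'$-stable closed subvarieties $B$, uniformly in $\gamma$ and $y$, the map $\HH(\gamma,y)\to H_c^*(X_\gamma(B),\cE_y)$ is an isomorphism. In particular $\HH(\gamma,y)$ is finite-dimensional.
\end{prop}

\begin{proof}
It suffices to show that $H_c^*(X_\gamma(O),\cE_y)=0$ for every orbit $O=K'gK/K$ with $\dist(x',gx)$ large. Take $m'$ as in Lemma \ref{lem:const}. Take $m''\ge m'$ such that $K'(m'')$ acts trivially on $X(O)$, and let $Y$ be the affine space $\gamma K'(m')/K'(m'')$. Consider
\[
\mathcal X=\{(\gamma',gK(m))\in Y\times X(O):g^{-1}\gamma'g\in K\},
\]
with the evident sheaf $\cE_y$. Choose a section $Y\to\gamma K'(m')$. By Lemma \ref{lem:const}, the map $(\gamma',g)\mapsto(\gamma',ag)$ is an isomorphism $Y\times X_\gamma(O)\to\mathcal X$ over $K_m$. So it is enough to prove $H^*_c(\mathcal X,\cE_y)=0$. We show that the cohomology of each fiber of $\mathcal X\to X(O)$ vanishes.

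Represent a point of $X(O)$ by $g\in G(F^{\ur})$. Choose an apartment over $F^{\ur}$ containing $x'$ and $gx$, and a chamber for which $x'-gx$ is dominant. Some simple root is large on $x'-gx$. Let $R$ be the unipotent radical of the corresponding maximal parabolic subgroup. All roots of $R$ are large on $x'-gx$, so
\[
R(\bF)\cap gKg^{-1}\subset K'(m').
\]
Let $\widetilde J$ be the image of this group modulo $K'(m'')$. It acts freely on the fiber over $g$ by right multiplication. Let $J\subset K_m$ be the group that Lemma \ref{lem:cusp} attaches to $g^{-1}Rg$. Each $\widetilde J$-orbit maps onto a coset of $J$, through a homomorphism $\widetilde J\to J$. The kernel is the image of $R(\bF)\cap gK(m)g^{-1}$, which is the exponential of a lattice, so it is connected and unipotent. By Lemma \ref{lem:cusp}, the cohomology of each orbit vanishes. Hence so does that of the fiber.
\end{proof}

\subsection{The action of the centralizer}
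Left translation by $g\in G(\bF)$ identifies $\HH(\gamma,y)$ with $\HH(g\gamma g^{-1},y)$. In particular $T(\bF)$ acts on $\HH(\gamma,y)$ by pullback. The kernel $T^0$ of the Kottwitz homomorphism $T(\bF)\to X_*(T)_I$ is connected and bounded. Apply Proposition \ref{prop:finite} to a group $K'$ containing $T^0$ and $\gamma$. Then $T^0$ acts on $X_\gamma(B)$ through a connected algebraic group, preserving the map to $K_m$. So it acts trivially on cohomology. We obtain a decomposition into generalized eigenspaces
\[
\HH(\gamma,y)=\bigoplus_{\kappa\in\wh T^I}\HH_\kappa .
\]
Put $\HH_s=\bigoplus_{\kappa\in s}\HH_\kappa$. If $\gamma\in G(F_n)$ and $y\in K_m(k_n)$, the Frobenius $\Fr_n$ permutes the $\HH_\kappa$ and preserves $\HH_s$. Define
\[
\Phi_s(\gamma,y)=\tr(\Fr_n\mid\HH_s)=\sum_{\kappa\in\wh T^{\Gamma_n}\cap s}\tr(\Fr_n\mid\HH_\kappa).
\]
This depends only on $y$ and the $G(F_n)$-conjugacy class of $\gamma$.

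\begin{lemma}\label{lem:trace}
On the elliptic set we have $\Phi_s(\,\cdot\,,y)=P_sO_y$, where
\[
O_y(\gamma)=\sum_{g\in X_\gamma(k_n)}\epsilon_n(y^{-1}g^{-1}\gamma g).
\]
\end{lemma}

\begin{proof}
Let $\gamma$ be elliptic. It lies in a $\sigma^n$-stable parahoric subgroup, and $X_\gamma(k_n)$ is finite by Lemma \ref{lem:fixed}(2). So Proposition \ref{prop:finite} and Grothendieck's trace formula give $O_y(\gamma)=\tr(\Fr_n\mid\HH(\gamma,y))$.

Apply this to $\gamma_t=g\gamma g^{-1}$. Translation by $g$ carries the endomorphism $t\circ\sigma^n$ of $X_\gamma$ to the endomorphism $\sigma^n$ of $X_{\gamma_t}$. Hence
\[
O_y(\gamma_t)=\tr(\Fr_n\circ t^*\mid\HH(\gamma,y))=\sum_{\kappa\in\wh T^{\Gamma_n}}\kappa(t)\tr(\Fr_n\mid\HH_\kappa).
\]
For the last equality, filter $\HH_\kappa$ by the powers of the maximal ideal of $\kappa$ in the group algebra of $X_*(T)_I$. This filtration is $\Fr_n$-stable, and $t^*$ acts on its graded pieces by $\kappa(t)$. Fourier inversion on $B(T)$ finishes the proof.
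\end{proof}

\subsection{Variation in families}\label{ssec:families}

\begin{prop}\label{prop:geom}
For large $m'$, the functions $1_{\le d}(\gamma)\Phi_s(\gamma,y)$ on $K[n]\times K_m(k_n)$ descend to a geometric function on $K_{m'}\times K_m$.
\end{prop}

\begin{proof}
They descend by Lemma \ref{lem:const}. Choose a section $K_{m'}\to K$ over $k$. One exists because $K_{m'}$ is affine and the parahoric group scheme is smooth. Let $Z=\Spec\Lambda$ be an irreducible locally closed subvariety of $\{\delta\le d\}\times K_m$. By Noetherian induction, it suffices to show that the function is geometric on a dense open subset of $Z$.

The section gives an element $\gamma\in G(W(\Lambda)[1/p])$, where $W$ denotes Witt vectors with coefficients in $\mathcal O_F$. By Proposition \ref{prop:finite} and base change, the spaces $\HH(\gamma,y)$ at the $\ol k$-points of $Z$ are the stalks of a graded constructible sheaf $\mathcal V$. Shrinking $Z$, we may assume that $\mathcal V$ is lisse. We must show that the subspaces $\HH_s$ form a subsheaf.

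The union of the rings $W(\Lambda[1/f])$, for $f\ne0$, is a henselian discrete valuation ring with uniformizer $\varpi$. Let $L$ be a finite Galois extension of its fraction field that splits the centralizer $T$ of $\gamma$. Let $L_0$ be the maximal unramified subextension, and let $\varpi_L$ be a uniformizer of $L$. For $\nu$ in a basis of $X_*(T)$, put
\[
t_\nu=\mathrm N_{L/L_0}\,\nu(\varpi_L)\in T(L_0).
\]
After shrinking $Z$, the field $L_0$ comes from a finite \'etale Galois cover $Z'=\Spec\Lambda'$ of $Z$. After shrinking again, the following are all defined over $W(\Lambda')[1/p]$: the minimal polynomial of $\varpi_L$, which is Eisenstein at every point; the action of $\operatorname{Gal}(L/L_0)$; the splitting of $T$; and the elements $t_\nu$. At every $\ol k$-point of $Z'$, the element $t_\nu$ then has Kottwitz invariant $\nu$, by the construction of the Kottwitz homomorphism \cite[\S7]{Kot97}.

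Translation by $t_\nu$ carries $X(B)\times Z'$ into $X(B')\times Z'$ for some $B'$. So the $t_\nu$ define commuting endomorphisms of $\mathcal V|_{Z'}$. The sum of their simultaneous generalized eigenspaces for $\kappa\in\wh T\cap s$ is a lisse subsheaf with stalks $\HH_s$. These stalks depend only on the image of the point in $Z$, so the subsheaf descends to $Z$.
\end{proof}

Identify $\Theta_\tau$ with the function $\tr\tau$ on $K_m(k_n)$. Extend $Q_{s,d}(n)$ by zero on the orthogonal complement of these functions.

\begin{cor}\label{cor:lef}
The operator $|K_m(k_n)|\,Q_{s,d}(n)$ is given by a geometric kernel on $K_m\times K_m$. Consequently $u_n^j\tr Q_{s,d}(n)^j$ is a Lefschetz sequence for every $j\ge1$.
\end{cor}

\begin{proof}
Given a function $f$ on $K_m(k_n)$, put $\Phi_f=1_{\le d}\sum_yf(y)\Phi_s(\,\cdot\,,y)$, extended by zero to unbounded elements. This is a class function on $G(F_n)$. By Lemmas \ref{lem:idem} and \ref{lem:trace} and formula \eqref{eq:frob}, its restriction to the elliptic set is
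\[
|K_m(k_n)|\sum_{\tau\in\cT_n}\langle f,\tr\tau\rangle\,1_{\le d}P_s\Theta_\tau ,
\]
where $\langle\,,\rangle$ is the normalized inner product on $K_m(k_n)$. Average $\Phi_f$ along the fibers of $K[n]\to K_m(k_n)$, and convolve the result with $\epsilon_n$. By \eqref{eq:weyl}, we obtain
\[
\sum_{\tau\in\cT_n}\langle\Phi_f,\Theta_\tau\rangle\tr\tau=|K_m(k_n)|\,Q_{s,d}(n)f .
\]
Each step has a geometric kernel, by Proposition \ref{prop:geom} and the construction of $\cE$. The trace of a $j$th power is then the sum of a geometric function over $K_m^j(k_n)$.
\end{proof}

\subsection{Assembly}\label{ssec:assembly}
By the \emph{mean} of a sequence we mean its Ces\`aro limit.

\begin{lemma}\label{lem:mean}
Let $b(n)\ge0$. Suppose that $u_n^ib(n)=L(n)+o(1)$ for some $i$ and some Lefschetz sequence $L$.
\begin{enumerate}
\item If $\theta\ge1$ and $b(n)=O(\theta^n)$, then the mean of $b(n)\theta^{-n}$ exists and is an integer. It is zero only if $b(n)=o(\theta^n)$.
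\item If $b(n)$ does not tend to $0$, then for some $\theta\ge1$ it is $O(\theta^n)$ but not $o(\theta^n)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $L(n)=\sum m_\alpha\alpha^n$ and put $g_\theta(n)=\sum_{|\alpha|=\theta}m_\alpha(\alpha/\theta)^n$. The mean of $g_\theta$ is $m_\theta$, and the mean of $|g_\theta|^2$ is $\sum_{|\alpha|=\theta}m_\alpha^2$. So if $\theta_0$ is the largest $|\alpha|$ that occurs, then $L$ is $O(\theta_0^n)$ but not $o(\theta_0^n)$. This gives (2).

In (1), it follows that no $|\alpha|$ exceeds $\theta$. Thus $b(n)\theta^{-n}=g_\theta(n)+o(1)$, which has mean $m_\theta\in\Z$. If a bounded non-negative sequence has mean zero, so does its square. In that case $g_\theta=0$.
\end{proof}

Fix $d$ as in Proposition \ref{prop:tail}. The matrix $Q_s(n)-Q_{s,d}(n)$ is positive semidefinite, and its trace tends to $0$. Both $Q_s(n)$ and $Q_{s,d}(n)$ have norm at most $1$. Hence
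\begin{equation}\label{eq:approx}
\tr Q_s(n)^i=\tr Q_{s,d}(n)^i+o(1)\qquad\text{for each }i\ge1.
\end{equation}

\begin{prop}\label{prop:large}
For all large $n$, the projector $E_n$ commutes with every $P_s$.
\end{prop}

\begin{proof}
Put
\[
\Delta(n)=\bigoplus_{s\in\mathcal S}\bigl(Q_s(n)-Q_s(n)^2\bigr),\qquad b_j(n)=\tr\Delta(n)^j .
\]
The summand indexed by $s$ is the matrix of $E_nP_s(1-E_n)P_sE_n$. It vanishes exactly when $E_n$ commutes with $P_s$. So we must show that $\Delta(n)=0$ for large $n$.

The matrix $\Delta(n)$ is Hermitian with eigenvalues in $[0,\frac14]$. By Corollary \ref{cor:denom}, the characteristic polynomial of $M^2\Delta(n)$ has coefficients in $\Z$. So if $\Delta(n)\ne0$, its non-zero eigenvalues have geometric mean at least $M^{-2}$. Their arithmetic mean is then also at least $M^{-2}$, and in particular $b_1(n)\ge M^{-2}$. By convexity we obtain, for all $n$ and $j$,
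\begin{equation}\label{eq:squeeze}
M^{2-2j}\,b_1(n)\le b_j(n)\le4^{1-j}\,b_1(n).
\end{equation}
By Corollary \ref{cor:lef} and \eqref{eq:approx}, $u_n^{2j}b_j(n)$ is a Lefschetz sequence up to $o(1)$.

Suppose that $\Delta(n)\ne0$ for infinitely many $n$. Then $b_1(n)$ does not tend to $0$. Choose $\theta$ for $b_1$ as in Lemma \ref{lem:mean}(2). By \eqref{eq:squeeze} and Lemma \ref{lem:mean}(1), the mean $\beta_j$ of $b_j(n)\theta^{-n}$ is an integer for every $j$, and $\beta_1>0$. Now \eqref{eq:squeeze} gives $0<\beta_j\le4^{1-j}\beta_1$. This is absurd for large $j$.
\end{proof}

It remains to return to $F$.

\begin{lemma}\label{lem:descent}
Let $\gamma\in G(F)$ be elliptic. There is an integer $e'\ge1$ such that, for all $n\equiv1\pmod{e'}$:
\begin{enumerate}
\item $\gamma$ is elliptic over $F_n$, and $(P_s\Phi)(\gamma)$ is given over $F_n$ by the same linear combination of the values $\Phi(\gamma_t)$, with $\gamma_t\in G(F)$, as over $F$;
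\item each $X_{\gamma_t}(k_n)$ lies over a closed $k$-subvariety $B$ independent of $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $e'$ be divisible by $|B(T)|$ and by the degree of the splitting field of $T$. Then $\Gamma_n$ and $\Gamma_1$ have the same image in $\operatorname{Aut}X_*(T)$. So $\gamma$ stays elliptic and $B(T)$ is unchanged. Over $F_n$, the element $\gamma_t$ is indexed by $t\sigma(t)\cdots\sigma^{n-1}(t)$, whose class is that of $t^n$ and hence of $t$. This proves (1). Part (2) follows from Lemma \ref{lem:fixed}(2), since $\gamma_t$ fixes a point of the building of $G(F)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Finiteness and supercuspidality were shown in Lemma \ref{lem:idem}.

(1) The kernel of $E_n$ is $E_n(\gamma,\gamma')=\sum_\tau\Theta_\tau(\gamma)\ol{\Theta_\tau(\gamma')}$. By \eqref{eq:frob} and Schur orthogonality,
\[
|K_m(k_n)|\,E_n(\gamma,\gamma')=\sum_{g\in X_\gamma(k_n)}\ \sum_{g'\in X_{\gamma'}(k_n)}\epsilon_n\bigl(g^{-1}\gamma g\cdot g'^{-1}\gamma'^{-1}g'\bigr).
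\]
Fix elliptic $\gamma,\gamma'\in G(F)$. Let $c(n)$ be $|K_m(k_n)|$ times the value at $(\gamma,\gamma')$ of the locally constant kernel of $P_sE_n-E_nP_s$. By Lemma \ref{lem:descent} and the displayed formula, $c(n)$ agrees with a Lefschetz sequence on a progression $n=1+e'i$, $i\ge0$. By Proposition \ref{prop:large}, it vanishes for large $i$. A finite sum of exponentials in $i$ with non-zero bases that vanishes for large $i$ vanishes identically. Hence $c(1)=0$, and $E_1$ commutes with $P_s$.

(2) By (1), it suffices to show that $\sum_\tau\dim(\tau)\Theta_\tau$ is orthogonal to every $\Theta=\sum c_\tau\Theta_\tau$ with $P_1\Theta=0$. By \eqref{eq:frob}, $\Theta$ is the orbital integral of $f=\sum c_\tau\tr\tau$. Consider its Shalika expansion near $1$ on an elliptic torus. The only term homogeneous of degree zero is the one for the identity element. It equals $f(1)$ times a non-zero constant that is the same for all elliptic tori \cite{Rog81}. So $P_1\Theta=0$ forces $f(1)=\sum c_\tau\dim\tau=0$, as required.

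Since $d(\pi_\tau)$ is proportional to $\dim\tau$, this proves stability on the elliptic set. For quasi-split $G$, a combination of discrete series characters that is stable on the elliptic set is a stable distribution \cite[Theorem 6.1]{Art96}.
\end{proof}

\subsection{Epipelagic almost characters}\label{ssec:epi}
We first justify the claim about extending $\lambda$. If $p\nmid|A|$, the central extension $N/\ker\lambda$ of $A$ by $\mathbf G_a$ splits uniquely, hence over $k$. If $G$ is split, the existence of a stable functional forces $r<1$. The bounded subgroup of a split maximal torus and the root groups of the affine roots vanishing at $x$ then give a splitting $G_{x,0}/G_{x,r+}\cong\mathsf G\ltimes\mathsf V$, and $\lambda$ extends trivially on $A$.

Let $\widetilde\cL$ be the resulting extension of $\cL_\lambda$ to $N$. The labeling $\pi(\xi,\psi)$ comes from the proof of Lemma \ref{lem:idem}. The class $\xi$ indexes the rational form, and $\rho$ is the product of $\psi$ with the trace function of $\widetilde\cL$ on that form.

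\begin{proof}[Proof of Theorem \ref{thm:epi}]
The bundle $\cM$ corresponds to a conjugacy class of elements $a\in A$ together with an irreducible representation of $Z_A(a)$. The $R_\cM$ form an orthonormal basis by the orthogonality relations for characters on a coset of $Z_A(a)$.

The same formula, with $\sigma^n$ in place of $\sigma$, defines a unit vector $R_n=\sum c_\tau(n)\Theta_\tau$ in $\mathcal H_n$. The function $f_n=\sum c_\tau(n)\tr\tau$ is the trace function of the direct image with compact supports of $\widetilde\cL\otimes\cM^\vee$ under $K_m\times^{N_m}N_m\to K_m$. So $f_n$ is geometric, and so is $\ol{f_n}$, by dualizing the local systems.

Put $p_s(n)=\|P_sR_n\|^2=\langle Q_s(n)f_n,f_n\rangle$. By Corollary \ref{cor:lef} and Proposition \ref{prop:tail}, $u_n^2p_s(n)$ is a Lefschetz sequence up to $o(1)$. By Lemma \ref{lem:mean}(1) with $\theta=1$, the means of the $p_s$ are non-negative integers. They add up to $1$. So there is one $s_0$ such that $p_s(n)\to0$ for all $s\ne s_0$.

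The sequence $p_s(n)$ takes only finitely many values. Indeed, $|\cT_n|\le|A|^2$, and the $c_\tau(n)$ lie in a fixed finite set. By Corollary \ref{cor:denom}, the entries of $MQ_s(n)$ are elements of $\Z[\zeta]$ all of whose conjugates have absolute value at most $M$. Therefore $P_sR_n=0$ for $s\ne s_0$ and large $n$.

Finally, fix an elliptic $\gamma\in G(F)$. By \eqref{eq:frob} and Lemma \ref{lem:descent}, $|K_m(k_n)|(P_sR_n)(\gamma)$ agrees with a Lefschetz sequence on a progression through $1$. As before, we conclude that $P_sR_1=0$ for $s\ne s_0$.
\end{proof}

\appendix

\section{Some estimates on the Weyl discriminant}

We need bounds that are uniform in $n$, so we include proofs. The first is essentially the fixed point estimate of Meyer and Solleveld \cite[\S4]{MS12}.

\begin{lemma}\label{lem:fixed}
There is a constant $c$, depending only on $G$, with the following property. Let $\gamma\in G(F_n)$ be bounded and regular with centralizer $T$. Let $z,z'$ be points of the building of $G(\bF)$ fixed by $\gamma$.
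\begin{enumerate}
\item We have $\dist(tz,z')\le c(1+\delta(\gamma))$ for some $t\in T(\bF)$.
\item If $\gamma$ is elliptic and $\sigma^n$ fixes $z$ and $z'$, then $\dist(z,z')\le c(1+\delta(\gamma))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\delta=\delta(\gamma)$. Embed the building, isometrically and Galois-equivariantly, in the building over the splitting field of $T_{F^{\ur}}$. Let $\mathcal A$ be the apartment of $T$, which $\gamma$ fixes pointwise. Write $z=uz_0$, with $z_0\in\mathcal A$ and $u$ in the unipotent radical of a Borel subgroup containing $T$. Then $u^{-1}\gamma u\gamma^{-1}$ fixes $z_0$.

In root coordinates, the $\alpha$-coordinate of this element is $(\alpha(\gamma)-1)u_\alpha$ plus an integral combination of monomials in the $u_\beta$, of weight $\alpha$ and degree at least $2$. Also $v(\alpha(\gamma)-1)\le\delta$. Induction on the height gives
\[
v(u_\alpha)+\alpha(z_0)\ge-(2\operatorname{ht}\alpha-1)\delta .
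\]
So $u$ fixes $z_0+2\delta\rho^\vee$, where $\rho^\vee$ is half the sum of the positive coroots. Hence $z$ lies within $2\delta|\rho^\vee|$ of $\mathcal A$, and the same holds for $z'$.

The projections of $z$ and $z'$ to $\mathcal A$ are fixed by inertia. The fixed set is an affine space under $X_*(T)^I\otimes\mathbf R$. The elements $\nu(\varpi)\in T(\bF)$ act on it by the translations in $X_*(T)^I$, and there are only finitely many possibilities for this lattice. This gives (1). In case (2) the projections are fixed by $\Gamma_n$, which has only one fixed point on $\mathcal A$.
\end{proof}

\begin{lemma}\label{lem:sublevel}
There is an integer $b\ge1$ with the following property. Suppose $q^n>b$, and let $z$ be a point of the building of $G(F_n)$. Then, for all $i$, the proportion of elements $\gamma$ of $\operatorname{Stab}_{K[n]}(z)$ with $\delta(\gamma)\ge i$ is at most $b\,q^{-n(i-b)/b}$.
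\end{lemma}

\begin{proof}
Let $P$ be the parabolic $F_n$-subgroup fixing the end of a geodesic ray from $x$ through $z$, with $P=G$ if $z=x$. Then $P(F_n)\cap K(m)$ fixes $z$. So it suffices to prove the bound on each coset of this group in $K[n]$. Fix an $\mathcal O_F$-basis of $\mathfrak k^\sigma$, and let $(e_j)$ be a basis of $\mathfrak p(F_n)\cap\mathfrak k$ in echelon form, with integral entries. We must study the power series
\[
\phi(w)=D\Bigl(\gamma\exp\bigl(\varpi^m\textstyle\sum_jw_je_j\bigr)\Bigr),\qquad\gamma\in K[n],\quad w_j\in\mathcal O_{F_n}.
\]
As $m$ is large, its coefficients of degree $a$ have valuation at least $a$.

Over an algebraically closed field, every coset of a Borel subgroup $B_0$ contains a regular element. Indeed, the set $B_0G^{\mathrm{reg}}B_0$ is open and contains $B_0$, which lies in the closure of every Bruhat cell. So every cell $B_0\gamma B_0$ contains a regular element, and each element of that cell is conjugate into $\gamma B_0$.

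The coefficients of $\phi$ are regular functions of $(\gamma,(e_j))$ on one of finitely many affine $F$-varieties, each the product of $G$ with a chart of the variety of parabolic subalgebras. By the previous paragraph they have no common zero, so they generate the unit ideal. Our points have uniformly bounded coordinates. Hence some coefficient of $\phi$ has valuation at most $b$, for a constant $b$ independent of $n$, $\gamma$ and $P$.

Divide $\phi$ by a coefficient of least valuation. Its reduction is a non-zero polynomial of some degree $b'\le b$. If $b'=0$, then $v(\phi)\le b$ everywhere and we are done. Otherwise, since $q^n>b$, a linear change of variables makes the coefficient of $w_1^{b'}$ a unit. Fix the other variables. By Weierstrass preparation, the series is a unit times a monic polynomial of degree $b'$ in $w_1$. So $v(\phi)\ge i$ forces $v(w_1-\omega)\ge(i-b)/b$ for one of its roots $\omega$, whenever $i\ge b$. The bound follows.
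\end{proof}

\begin{prop}\label{prop:tail}
For all large $d$, we have $\sum_{\tau\in\cT_n}\int_{\delta>d}|\Theta_\tau|^2\,d\mu\to0$ as $n\to\infty$.
\end{prop}

\begin{proof}
Let $a(\gamma)$ be the number of fixed points of $\gamma$ on $G(F_n)/K[n]$. By \eqref{eq:frob}, we have $\sum_\tau|\Theta_\tau|^2\le|K_m(k_n)|\,a^2$. By Weyl's integration formula, $\int_{\delta=i}a^2\,d\mu$ is the average over $K[n]$ of the function $a$, restricted to the elliptic elements with $\delta=i$. This average is a sum over the double cosets $K[n]gK[n]$. The term for $g$ is the proportion of $\operatorname{Stab}_{K[n]}(gx)$ consisting of such elements.

By Lemma \ref{lem:fixed}(2), the term vanishes unless $\dist(x,gx)\le c(1+i)$. The double cosets are represented in the affine Weyl group of $G$ over $\bF$. So at most $C(1+i)^{\operatorname{rank}G}$ of them contribute, with $C$ independent of $n$. By Lemma \ref{lem:sublevel}, the sum in the statement is at most
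\[
Cb\,|K_m(k_n)|\sum_{i>d}(1+i)^{\operatorname{rank}G}q^{-n(i-b)/b}.
\]
This tends to $0$ once $d>b(\dim K_m+1)$.
\end{proof}

\end{document}
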